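\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\K}{\mathbb{K}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\begin{document}
\title{Recognizing $f$-vectors of simplicial balls is NP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that it is NP-hard to decide whether a given vector is the $f$-vector of a simplicial ball. Thus, unless $\mathrm{P}=\mathrm{NP}$, the Kruskal--Katona theorem and the $g$-theorem have no efficiently checkable counterpart for balls. This gives a negative answer to the characterization problem raised by L.~Billera and C.~Lee in 1981.
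\end{abstract}

\maketitle

\section{Introduction}

A \emph{simplicial ball} (\emph{sphere}) is a simplicial complex whose geometric realization is homeomorphic to a ball (sphere).

\begin{definition}
The \emph{$h$-vector} $(h_0,\dots,h_d)$ of a simplicial complex $\Delta$ of dimension $d-1$ is given by
$$h_\Delta(t)=\sum_{i=0}^d h_it^i=\sum_{\sigma\in\Delta}t^{|\sigma|}(1-t)^{d-|\sigma|}.$$
\end{definition}

The $f$-vector and the $h$-vector can be computed from each other in polynomial time. Throughout, a vector is given as the list of its entries written in binary.
\smallskip

The Kruskal--Katona theorem describes the $f$-vectors of all simplicial complexes. For spheres the corresponding description is the $g$-theorem.

\begin{theorem}\label{gthm}\emph{(\cite{bl1,st1,ad,pp})}
A vector $(h_0,\dots,h_d)$ is the $h$-vector of a simplicial sphere if and only if $h_i=h_{d-i}$ for all $i$, and $(h_0,h_1-h_0,\dots,h_{\lfloor d/2\rfloor}-h_{\lfloor d/2\rfloor-1})$ is the Hilbert function of a standard graded algebra.
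\end{theorem}

Both descriptions amount to inequalities between binomial expansions, which can be checked in polynomial time. Nevo \cite{ne} proposed computational complexity as a test of whether a set of $f$-vectors admits such a description.

The next natural class is that of balls. Billera and Lee \cite{bl2} asked for a characterization of their $f$-vectors and conjectured one of the same kind. It holds in dimensions at most four \cite{ls,ko}, but Kolins \cite{ko} disproved it in every higher dimension. Further necessary conditions were found recently by Grisales G\'omez, Murai and Novik \cite{gmn}.

We show that no such list of conditions can be complete, unless $\mathrm{P}=\mathrm{NP}$: recognizing $f$-vectors of balls is NP-hard (Theorem \ref{main}).

The proof starts from the principle that extremal face numbers force structure. Herzog and Hibi \cite{hh} showed that equality in the Kruskal--Katona inequality makes a pure complex Cohen--Macaulay, and Laso\'n \cite{la} showed that it makes the complex vertex decomposable. Kolins' counterexamples exploit equality in Macaulay's inequality. We force equality twice, once for the boundary of a ball and once for the ball itself. Each equality produces a flag of linear subspaces. The rest of the $h$-vector records the relative position of the two flags, and this is enough to encode a hard matching problem. We first collect the tools.

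\subsection{Balls and face rings}

Let $\K$ be an algebraically closed field of characteristic $2$. Homology balls and spheres are taken over $\K$, and every simplicial ball is a homology ball. We refer to \cite{st2} for the face ring $\K[\Delta]$ and for the following facts. If $B$ is a homology ball of dimension $d-1$, then $B$ is Cohen--Macaulay, both $\partial B$ and $B\cup(v*\partial B)$ are homology spheres, and
\begin{equation}\label{int}
\sum_{\sigma\in B\setminus\partial B}t^{|\sigma|}(1-t)^{d-|\sigma|}=t^dh_B(1/t).
\end{equation}
Subtracting this from $h_B(t)$ gives
\begin{equation}\label{bd}
(1-t)h_{\partial B}(t)=h_B(t)-t^dh_B(1/t).
\end{equation}

We use the Lefschetz theorem behind Theorem \ref{gthm}.

\begin{theorem}\label{lef}\emph{(\cite{pp,app,kx}, see also \cite{ad})}
Let $\Sigma$ be a homology sphere of dimension $d-1$, let $\theta_1,\dots,\theta_d,\ell$ be generic linear forms, and let $A=\K[\Sigma]/(\theta_1,\dots,\theta_d)$. Then multiplication by $\ell$ from $A_{i-1}$ to $A_i$ is injective for $i\le d/2$.
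\end{theorem}

We also need three facts of PL topology \cite{dk,rs}. A shellable proper subcomplex of full dimension in a simplicial sphere is a PL ball. The closure of the complement of a full-dimensional PL ball in a PL sphere is a PL ball with the same boundary. A PL homeomorphism between the boundaries of two PL balls extends to the balls.

\subsection{Macaulay and Gotzmann theorems}

All ideals are homogeneous, and $\Hilb$ denotes the Hilbert series. We put
$$s=\frac1{1-t},\qquad [e]=1+t+\dots+t^{e-1}.$$
The coefficient of $t^j$ in a series $P$ is denoted by $P_j$. Inequalities between series are coefficientwise. A monomial ideal is \emph{lex} if in every degree it is spanned by the lexicographically largest monomials.

\begin{theorem}\label{mg}\emph{(Macaulay, Gotzmann \cite{go}; see \cite{bh}, Chapter 4)}
For every ideal $\fb$ of a polynomial ring there is a unique lex ideal $\fb^{\mathrm{lex}}$ with the same Hilbert series. If $\fb$ is generated in degrees at most $j$ and $\fb^{\mathrm{lex}}$ has no minimal generator of degree $j+1$, then $\fb^{\mathrm{lex}}$ is generated in degrees at most $j$.
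\end{theorem}

Let $S$ be a polynomial ring over $\K$ in $n+3$ variables. A \emph{type} is a sequence $e=(e_1,\dots,e_{n+1})$ of integers greater than $1$. We write $\alpha_k=e_1+\dots+e_k$ and $\alpha_0=0$. The following ideals were studied by Murai and Hibi \cite{mh}.

\begin{definition}
Let $u_1,\dots,u_n\in S$ be independent linear forms, and let $\varphi_k\in S$ be a form of degree $e_k$ outside the ideal $(u_1,\dots,u_{k-1})$. Put $F_k=\varphi_1\cdots\varphi_k$ and $F_0=1$. The ideal
$$(F_1u_1,\ \dots,\ F_nu_n,\ F_{n+1})$$
is called \emph{critical of type $e$}.
\end{definition}

For example, let $L_e$ be spanned by the monomials whose first $n+1$ exponents form a sequence lexicographically at least $e$. It is a critical ideal, with $u_k$ the $k$-th variable and $\varphi_k$ its $e_k$-th power. It is lex, it is generated in degrees at most $\alpha_{n+1}$, and
\begin{equation}\label{He}
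H_e:=\Hilb(S/L_e)=\sum_{k=1}^{n+1}t^{\alpha_{k-1}}[e_k]\,s^{n+3-k}.
\end{equation}

\subsection{Numerical matching}

An instance of \emph{numerical matching with target sums} consists of positive integers $a_i,b_i,c_i$, for $i=1,\dots,m$. It is \emph{solvable} if the $a_i$ and the $b_i$ can be reordered so that $a_i+b_i=c_i$ for every $i$.

\begin{theorem}\label{nmts}\emph{(\cite{gj}, Problem SP17)}
Deciding whether an instance is solvable is NP-complete, even when the numbers are written in unary.
\end{theorem}

\section{The main result}

We begin by attaching an algebra and an ideal to a ball. The argument is of a standard kind, compare \cite{bl2,st3}.

\begin{lemma}\label{algebra}
Let $(h_0,\dots,h_d)$ be the $h$-vector of a homology ball $B$. There are a standard graded algebra $A$, an ideal $\omega\subset A$ and an element $\ell\in A_1$ such that for all $i\le(d-1)/2$ we have $\dim A_i=h_i$, $\dim\omega_i=h_{d-i}$, and multiplication by $\ell$ from $\omega_{i-1}$ to $\omega_i$ is injective.
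\end{lemma}

\begin{proof}
Let $\Sigma=B\cup(v*\partial B)$, and let $\Omega$ be spanned by the monomials whose support is an interior face of $B$. We have exact sequences
$$0\to\Omega\to\K[\Sigma]\to\K[v*\partial B]\to0,\qquad 0\to\Omega\to\K[B]\to\K[\partial B]\to0.$$
Take generic linear forms $\Theta=(\theta_1,\dots,\theta_d)$ and $\ell$. The sequence $\Theta$ is regular on $\K[\Sigma]$ and on $\K[v*\partial B]$, so $\Omega/\Theta\Omega$ embeds in $\K[\Sigma]/(\Theta)$. By (\ref{int}) its Hilbert series is $h_\Sigma(t)-h_{\partial B}(t)=t^dh_B(1/t)$. By Theorem \ref{lef}, multiplication by $\ell$ is injective on it in the required degrees.

Let $A=\K[B]/(\Theta)$, and let $\omega$ be the image of $\Omega$ in $A$. Then $\dim A_i=h_i$ and $A/\omega=\K[\partial B]/(\Theta)$. Apply Theorem \ref{lef} to $\partial B$, with $\theta_d$ in the role of $\ell$. Together with (\ref{bd}) it gives $\dim(A/\omega)_i=h_i-h_{d-i}$ for $i\le(d-1)/2$. In these degrees $\dim\omega_i=h_{d-i}$, so the surjection $\Omega/\Theta\Omega\to\omega$ is an isomorphism.
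\end{proof}

Next we construct balls from pairs of order ideals, that is, of nonempty subsets of $\N^r$ closed under decreasing coordinates. The degree of a vector is the sum of its coordinates. The building blocks are the balls obtained by polarization, see \cite{mu}. Removing a ball from a sphere is also the basis of the construction in \cite{ko}.

\begin{lemma}\label{ball}
Let $r\ge1$, and let $G\subset\N^{r}\times\N$ and $U\subset\N^r$ be order ideals whose elements have degree at most $D$. Let $Q=G\cap(U\times\N)$. Denote by $g_i$ the number of elements of degree $i$ in $G$, and by $w_i$ their number in $(U\times\N)\setminus Q$. For every $d\ge(r+1)(D+1)$ there is a PL ball of dimension $d-1$ with
$$h_i=g_i+w_i\quad\text{and}\quad h_{d-i}=w_i\qquad\text{for all }i\le d/2.$$
\end{lemma}

\begin{proof}
Take disjoint sets $X_v=\{x_{v,0},x_{v,1},\dots\}$, for $v=1,\dots,r+1$. The first $r$ have size $D+2$, and the last has size $d+1-r(D+1)\ge D+2$.For an order ideal $O\subset\{0,\dots,D\}^p$, where $p\in\{r,r+1\}$, let $\langle O\rangle$ be the complex with facets
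$$\sigma_a=(X_1\cup\dots\cup X_p)\setminus\{x_{1,a_1},\dots,x_{p,a_p}\},\qquad a\in O.$$
It is a proper subcomplex of the sphere $\partial X_1*\dots*\partial X_p$. For a face $\sigma$ of this sphere, let $a(\sigma)_v$ be the least $i$ with $x_{v,i}\notin\sigma$. Then
\begin{equation}\label{face}
\sigma\in\langle O\rangle\iff a(\sigma)\in O.
\end{equation}
The faces with $a(\sigma)=a$ form the interval from $\{x_{v,i}:i<a_v\}$ to $\sigma_a$. Hence ordering $O$ by degree gives a shelling. So $\langle O\rangle$ is a PL ball, and its $h$-polynomial is $O(t)=\sum_{a\in O}t^{\deg a}$.

The balls $\langle Q\rangle\subset\langle G\rangle$ have dimension $d-1$. The join $K$ of $\langle U\rangle$ with the full simplex on $X_{r+1}$ is a PL ball of dimension $d$. Let $\Sigma=\partial K$. By (\ref{bd}),
$$h_\Sigma(t)=s\big(U(t)-t^{d+1}U(1/t)\big).$$
Every facet of $\langle Q\rangle$ lies in exactly one facet of $K$, so $\langle Q\rangle\subset\Sigma$. By (\ref{face}) we have $\langle G\rangle\cap K=\langle Q\rangle$. Therefore $\langle G\rangle\cap\Sigma=\langle Q\rangle$.

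Let $Q'$ be the closure of $\Sigma\setminus\langle Q\rangle$. It is a PL ball, and it meets $\langle G\rangle$ exactly in $\partial Q'=\partial\langle Q\rangle$. An interior face of $\langle Q\rangle$ has the same link in $\langle Q\rangle$ and in $\langle G\rangle$. So we may remove all these faces from $\langle G\rangle$ and add $Q'$, obtaining a simplicial complex $B$. The identity of $\partial\langle Q\rangle$ extends to a PL homeomorphism $\langle Q\rangle\to Q'$, and then, by the identity elsewhere, to a PL homeomorphism $\langle G\rangle\to B$. Thus $B$ is a PL ball.

Counting faces with the help of (\ref{int}), we get
$$h_B(t)=G(t)+h_\Sigma(t)-Q(t)-t^dQ(1/t).$$
We have $D<d/2$. So for $i\le d/2$ both $h_i(\Sigma)$ and $h_{d-i}(\Sigma)$ equal the number of elements of degree $i$ in $U\times\N$, and the assertion follows.
\end{proof}

The next lemma says that two values of a Hilbert function can force an ideal to be critical. It is essentially known, see \cite{mh,ss}. We include a proof of the form we need.

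\begin{lemma}\label{rigid}
Let $e$ be a type and $j\ge\alpha_{n+1}$. Let $\fa\subset S$ be an ideal with $\dim(S/\fa)_i=(H_e)_i$ for $i=j,j+1$. Then there is a critical ideal $J$ of type $e$ such that $\Hilb(S/J)=H_e$ and $\fa_i\subset J_i$ for all $i\le j+1$.
\end{lemma}

\begin{proof}
Let $\fb$ be generated by the elements of $\fa$ of degree at most $j$. Then $\fb^{\mathrm{lex}}_j=(L_e)_j$, so $\fb^{\mathrm{lex}}_{j+1}\supset(L_e)_{j+1}$. As $\fb_{j+1}\subset\fa_{j+1}$, both inclusions are equalities. By Theorem \ref{mg}, the series $\Hilb(S/\fb)$ agrees with $H_e$ from degree $j$ on. Let $J$ be the saturation of $\fb$. It contains $\fa_i$ for $i\le j+1$, and $\Hilb(S/J)$ agrees with $H_e$ in large degrees.

Some linear form is a nonzerodivisor on $S/J$. So $(1-t)\Hilb(S/J)$ is the Hilbert series of the quotient by a lex ideal $L'$ in $n+2$ variables. Similarly $(1-t)H_e$ belongs to the lex ideal $L$ in $n+2$ variables which has the same generators as $L_e$. The ideals $L$ and $L'$ agree in large degrees, and the generators of $L$ do not involve the last variable. Hence $L'\subset L$, that is, $(1-t)\Hilb(S/J)\ge(1-t)H_e$. The partial sums of the two sides are eventually equal, so $\Hilb(S/J)=H_e$.

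It remains to show that every ideal $J$ with $\Hilb(S/J)=H_e$ is critical of type $e$. We use induction on $n$. Write $J=\varphi_1J'$, where $\varphi_1$ is the greatest common divisor of the elements of $J$. Then
$$H_e=[\deg\varphi_1]\,s^{n+2}+t^{\deg\varphi_1}\Hilb(S/J'),$$
and the last term has a pole of order at most $n+1$ at $t=1$. Comparison with (\ref{He}) gives $\deg\varphi_1=e_1$. If $n=0$, then $J'=S$ and we are done. Otherwise $\Hilb(S/J')=H_{(e_2,\dots,e_{n+1})}$, which has $n+2$ as its coefficient of $t$. So $J'$ contains a linear form $u_1$, and we apply the inductive hypothesis to $J'/(u_1)$ in $S/(u_1)$.
\end{proof}

Now we study the sum of two critical ideals. Let $I$ be critical of type $e$, and let $J$ be critical of type $e'$. The data of $J$ are denoted by primed letters. A \emph{cell} is a pair $(k,l)$ with $1\le k,l\le n+1$. To each cell we attach
$$o_{kl}=\alpha_{k-1}+\alpha'_{l-1},\qquad T_{kl}=t^{o_{kl}}[e_k][e'_l],$$
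$$W_{kl}=\operatorname{span}(u_1,\dots,u_{k-1},u'_1,\dots,u'_{l-1}),\qquad \nu_{kl}=n+3-\dim W_{kl}.$$
The numbers $\nu_{kl}$ describe the relative position of the two flags, and they weakly decrease in $k$ and in $l$. A cell is \emph{regular} if $\varphi_k,\varphi'_l$ is a regular sequence in $S/(W_{kl})$, which is a polynomial ring in $\nu_{kl}$ variables. Otherwise it is \emph{singular}.

\begin{lemma}\label{sum}
Let $H=\Hilb(S/(I+J))$ and $Y=\sum_{\nu_{kl}\ge4}T_{kl}\,s^{\nu_{kl}-2}$.
\begin{enumerate}
\item We have $H\ge Y$.
\item If a cell $(k_0,l_0)$ is singular and $\nu=\nu_{k_0l_0}\ge4$, then
$$H\ge t^{o_{k_0l_0}}s^{\nu-1}+\sum_{\nu_{kl}>\nu}T_{kl}\,s^{\nu_{kl}-2}.$$
\item If all cells with $\nu_{kl}\ge4$ are regular, then $H\le Y+(n+1)^2s^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a filtration which exists for arbitrary forms $\varphi_k,\varphi'_l$ of the given degrees. Put $\mu_{kl}=F_{k-1}F'_{l-1}$ and $\fq_{kl}=(W_{kl},\varphi_k,\varphi'_l)$. Order the cells lexicographically. Let $\fb_{kl}$ be generated by $I+J$ and by the forms $\mu$ of all cells later than $(k,l)$. As $\mu_{11}=1$, the cyclic modules
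$$E_{kl}=(\fb_{kl}+(\mu_{kl}))/\fb_{kl}$$
are the successive quotients of a filtration of $S/(I+J)$.

The products of $\mu_{kl}$ with $W_{kl}$ lie in $I+J$. The product $\varphi_k\mu_{kl}$ equals $\mu_{k+1,l}$ or lies in $I$, and similarly for $\varphi'_l\mu_{kl}$. So $\fq_{kl}$ annihilates $E_{kl}$. On the other hand $\fb_{kl}\subset\fq_{kl}$, because $I+J\subset\fq_{kl}$ and every later $\mu$ is divisible by $\varphi_k$ or $\varphi'_l$. Hence for every ideal $\fp\supset\fq_{kl}$ we have surjections
\begin{equation}\label{sur}
(S/\fq_{kl})(-o_{kl})\to E_{kl}\to\mu_{kl}\cdot(S/\fp).
\end{equation}
For a regular cell $t^{o_{kl}}\Hilb(S/\fq_{kl})=T_{kl}s^{\nu_{kl}-2}$. For a cell with $\nu_{kl}\le3$ this series is at most $s^3$. This proves (3).

For the lower bounds fix a degree $j$ and the linear forms, and let the tuple of all $\varphi_k,\varphi'_l$ vary in a linear space containing the given tuple. The number $\dim(I+J)_j$ is the rank of a matrix depending polynomially on the tuple. So $H_j$ is smallest at a generic tuple, and it suffices to bound it there.

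Call a cell \emph{good} if $\varphi_k,\varphi'_l$ is a regular sequence in $S/(W_{kl})$ and remains one after appending any one of the forms $\varphi_i$ with $i<k$, or $\varphi'_i$ with $i<l$. Each of these conditions is open. For a good cell $\mu_{kl}$ is a nonzerodivisor on $S/\fq_{kl}$, so (\ref{sur}) with $\fp=\fq_{kl}$ gives $\Hilb(E_{kl})=T_{kl}s^{\nu_{kl}-2}$. In the space of all tuples, every cell with $\nu_{kl}\ge3$ is generically good. This proves (1).

In case (2), the forms $\varphi_{k_0},\varphi'_{l_0}$ generate an ideal of height at most one in $S/(W_{k_0l_0})$. So there is a homogeneous prime $\fp\supset\fq_{k_0l_0}$ with $\dim S/\fp=\nu-1$. We take the space of tuples with $\varphi_{k_0},\varphi'_{l_0}\in\fp$, all other forms being arbitrary. Generically $\mu_{k_0l_0}\notin\fp$, and then (\ref{sur}) and Noether normalization give
$$\Hilb(E_{k_0l_0})\ge t^{o_{k_0l_0}}\Hilb(S/\fp)\ge t^{o_{k_0l_0}}s^{\nu-1}.$$
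Consider a cell with $\nu_{kl}>\nu$. It has $k<k_0$ or $l<l_0$, so each condition for it to be good involves at most one of the two restricted forms. That form can be chosen nonzero modulo $(W_{kl})$, for instance as a power of an element of $W_{k_0l_0}\setminus W_{kl}$. The other forms in the condition are unrestricted, so the condition can be satisfied. Thus the cell is generically good, and (2) follows.
\end{proof}

We are in a position to describe the reduction. Take an instance of numerical matching with all numbers at most $M$. We may assume that $\sum c_i=\sum a_i+\sum b_i$, as otherwise it is unsolvable. Adding $M$, $2M$ and $3M$ to the $a_i$, $b_i$ and $c_i$ respectively does not affect solvability, and afterwards
\begin{equation}\label{ranges}
M<a_i\le2M<b_j\le3M<c_k\le4M\qquad\text{for all }i,j,k.
\end{equation}

\emph{The types.} Let $n=2m^2$ and $R=4mM$. We define pairs $(p_k,r_k)$ for $k=1,\dots,n+1$. For even $k$ they run through the $m^2$ pairs $(a_i,b_j)$. For odd $k$ we put
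$$p_k=R+r_{k+1},\qquad r_k=R+p_{k-1},$$
where $p_0=r_{n+2}=0$. Further, let
$$\lambda=\sum_k(p_k+r_k),\qquad L=50\lambda^4,\qquad e_k=Lp_k,\qquad e'_{n+2-k}=Lr_k.$$
We write $N=\lambda L=\alpha_{n+1}+\alpha'_{n+1}$. Note that $m,n+3\le\lambda\le N$ and $N>200$, and that $\sum T_{kl}(1)\le N^2$, where the sum is over all cells.

A cell is \emph{low} if $k+l\le n+1$, and \emph{diagonal} if $k+l=n+2$. A diagonal cell is \emph{even} or \emph{odd} according to the parity of $k$. For a diagonal cell
$$o_{kl}=L\Big(\sum_{i<k}p_i+\sum_{i>k}r_i\Big).$$
For even $k<n$ we have $p_k+p_{k+1}=r_{k+1}+r_{k+2}$. Hence all even diagonal cells have the same value of $o_{kl}$. We call it $o$, and note that $o+4ML\le N$.

\emph{The target series.} Let
$$\tau=s^2t^o\sum_{i=1}^m\big(1-t^{La_i}-t^{Lb_i}+t^{Lc_i}\big).$$
The sum has a double zero at $t=1$, so $\tau$ is a polynomial of degree at most $N-2$. The absolute values of its coefficients add up to at most $4mN^2$. Moreover
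\begin{equation}\label{area}
\tau(1)=\frac{L^2}{2}\sum_{i=1}^m(c_i^2-a_i^2-b_i^2)<L^2R^2.
\end{equation}
Put $\nu^0_{kl}=\max(3,n+5-k-l)$, so that $\nu^0_{kl}\ge4$ exactly for low cells. Define
\begin{equation}\label{q}
q=\sum_{\text{all cells}}T_{kl}\,s^{\nu^0_{kl}-2}+(s^2-s)\tau.
\end{equation}

\emph{The vector.} Let $D=N^5+2$, and choose any $d\ge(n+3)(D+1)$. Put
$$(g_i,w_i)=\begin{cases}\big((H_e)_i,\ (H_{e'})_i-q_i\big)&\text{for }i\le N^5,\\[2pt] \big(0,\ (H_{e'})_{\min(i,D)}\big)&\text{for }i>N^5.\end{cases}$$
The vector $h=(h_0,\dots,h_d)$ is defined by
\begin{equation}\label{h}
h_i=g_i+w_i\quad\text{and}\quad h_{d-i}=w_i\qquad\text{for }i\le d/2.
\end{equation}
This is consistent, because $g_i=0$ for $i>N^5$. The series $H_e$, $H_{e'}$ and $q$ all have $n+3$ as the coefficient of $t$, so $h_1=n+3$.

\begin{lemma}\label{yes}
If the instance is solvable, then $h$ is the $h$-vector of a PL ball.
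\end{lemma}

\begin{proof}
A solution picks $m$ pairs $(a_i,b_j)$, hence a set $\Lambda$ of $m$ even diagonal cells with $\sum_\Lambda T_{kl}=\tau$. Let $S=\K[x_1,\dots,x_n,y,y',z]$. Let $x'_1,\dots,x'_n$ be obtained from the sequence $x_n,\dots,x_1$ by interchanging $x_{k-1}$ and $x_k$ for each $(k,l)\in\Lambda$. These transpositions are disjoint. Consider the critical monomial ideals
$$I=(y^{\alpha_1}x_1,\dots,y^{\alpha_n}x_n,\,y^{\alpha_{n+1}}),\qquad J=(y'^{\,\alpha'_1}x'_1,\dots,y'^{\,\alpha'_n}x'_n,\,y'^{\,\alpha'_{n+1}}).$$
Without the interchanges we would have $\nu_{kl}=\nu^0_{kl}$ for all cells. The interchange for $(k,l)\in\Lambda$ raises $\nu_{kl}$ from $3$ to $4$ and affects no other cell.

Suppose that in a monomial the exponent of $y$ lies in $[\alpha_{k-1},\alpha_k)$ and the exponent of $y'$ lies in $[\alpha'_{l-1},\alpha'_l)$. Such a monomial is outside $I+J$ exactly when it contains no variable from $W_{kl}$. Therefore
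$$\Hilb(S/(I+J))=\sum_{\text{all cells}}T_{kl}\,s^{\nu_{kl}-2}=q.$$
In the same way $\Hilb(S/I)=H_e$ and $\Hilb(S/J)=H_{e'}$.

Let $G$ consist of the monomials outside $I$ of degree at most $N^5$. Let $U$ consist of the monomials outside $J$ of degree at most $D$ which do not contain $z$. We apply Lemma \ref{ball} with $r=n+2$, the last coordinate being the exponent of $z$. The generators of $J$ do not involve $z$, so $U\times\N$ has $(H_{e'})_{\min(i,D)}$ elements of degree $i$. The set $Q$ consists of the monomials outside $I+J$ of degree at most $N^5$. So the lemma gives a ball with the $h$-vector (\ref{h}).
\end{proof}

For the converse we have to deal with arbitrary critical ideals. One coefficient of large degree will exclude degenerate positions. The coefficients of small degree will then exhibit a matching.

\begin{lemma}\label{no}
Let $I,J$ be critical ideals of types $e,e'$. If $\Hilb(S/(I+J))$ agrees with $q$ in all degrees up to $N^5$, then the instance is solvable.
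\end{lemma}

\begin{proof}
Let $P$ be the part of the sum in (\ref{q}) coming from the low cells. The series $q-P-s^2\tau$ equals $s$ times a polynomial, and the bounds on $T_{kl}$ and $\tau$ give
\begin{equation}\label{err}
\big|(q-P-s^2\tau)_j\big|\le N^2+4mN^2\le5\lambda N^2\qquad\text{for all }j.
\end{equation}
Also $|(s^2\tau)_j|\le4mN^2(j+1)$. Hence
\begin{equation}\label{lin}
q_j-P_j\le13N^3j\qquad\text{for }j\ge1.
\end{equation}
For a low cell we have $\nu_{kl}\ge\nu^0_{kl}$, as $W_{kl}$ is spanned by $k+l-2$ forms. In the first two steps below we take $j=N^5$.

\emph{Step 1: $\nu_{kl}=\nu^0_{kl}$ for low cells, and $\nu_{kl}\le4$ for the others.} Suppose that this fails at $(k,l)$. Then $\nu_{kl}\ge5$, and the contribution of this cell to $Y$ exceeds its contribution to $P$ by at least
$$T_{kl}\big(s^{\nu_{kl}-2}-s^{\nu_{kl}-3}\big)\ge t^{o_{kl}+1}s^3.$$
By Lemma \ref{sum}(1) we get $q_j-P_j\ge(j-N)^2/2\ge j^2/8$, which contradicts (\ref{lin}).

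\emph{Step 2: all cells with $\nu_{kl}\ge4$ are regular.} Suppose that there is a singular cell with $\nu_{k_0l_0}=\nu\ge4$, and put $\beta=\binom{j+\nu-3}{\nu-3}\ge j$. The low cells with $\nu_{kl}\le\nu$ contribute at most $N^2\beta$ to $P_j$. So Lemma \ref{sum}(2) gives
$$q_j-P_j\ge\binom{j-N+\nu-2}{\nu-2}-N^2\beta.$$
As $\nu\le N$, the binomial coefficient is at least
$$\frac{j-N}{N}\binom{j-N+\nu-3}{\nu-3}\ge\frac{j-N}{N}\Big(1-\frac Nj\Big)^{N}\beta\ge\frac{N^4}{4}\beta.$$
Thus $q_j-P_j\ge(N^4/4-N^2)j$, which again contradicts (\ref{lin}).

\emph{Step 3: an exact identity.} Let $\Lambda$ be the set of cells which are not low and have $\nu_{kl}=4$. By Step 1 we have $Y=P+s^2\sum_\Lambda T_{kl}$. Consider
$$\Phi=(1-t)^2\Big(\sum_\Lambda T_{kl}-\tau\Big).$$
This is a polynomial in $t^L$ with integer coefficients, of degree at most $N$ in $t$. It satisfies
$$s^4\Phi=(Y-q)+(q-P-s^2\tau).$$
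By Step 2, parts (1) and (3) of Lemma \ref{sum}, and (\ref{err}), for every $j<2N$ we have
$$\big|(s^4\Phi)_j\big|\le(n+1)^2\binom{j+2}{2}+5\lambda N^2\le8\lambda^2N^2=8\lambda^4L^2<\frac{L^3}{6}.$$
If $\Phi\ne0$ and its lowest term has degree $i$, then $(s^4\Phi)_{i+L-1}$ is a nonzero integer multiple of $\binom{L+2}{3}>L^3/6$. This is impossible, so
\begin{equation}\label{id}
\sum_\Lambda T_{kl}=\tau.
\end{equation}

\emph{Step 4: the matching.} An odd diagonal cell has $T_{kl}(1)\ge L^2R^2$. By (\ref{area}) and (\ref{id}) it is not in $\Lambda$. Suppose that $\Lambda$ contains a cell $(k,l)$ with $k+l>n+2$. By monotonicity of $\nu$ and Step 1, it then contains the diagonal cells $(k,n+2-k)$ and $(k-1,n+3-k)$, one of which is odd. Hence $\Lambda$ consists of even diagonal cells. Multiplying (\ref{id}) by $(1-t)^2t^{-o}$ and replacing $t^L$ by $t$, we obtain
$$\sum_{(k,l)\in\Lambda}\big(1-t^{p_k}-t^{r_k}+t^{p_k+r_k}\big)=\sum_{i=1}^m\big(1-t^{a_i}-t^{b_i}+t^{c_i}\big).$$
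By (\ref{ranges}), the four kinds of terms have exponents in disjoint ranges. So $|\Lambda|=m$, and the numbers $p_k$, $r_k$ and $p_k+r_k$ form the same multisets as the $a_i$, the $b_i$ and the $c_i$, respectively. This is a solution.
\end{proof}

We can now put the pieces together.

\begin{theorem}\label{main}
It is NP-hard to decide whether a given integer vector is the $f$-vector (equivalently, the $h$-vector) of a simplicial ball. The same holds for every class of complexes which contains all PL balls and consists of homology balls.
\end{theorem}

\begin{proof}
Take $d=(n+3)(D+1)$. The numbers $n$, $N$ and $d$ are bounded by polynomials in $m$ and $M$. The entries of $h$ are explicit sums of binomial coefficients with polynomially bounded arguments. So $h$ can be computed in time polynomial in $m$ and $M$. By Theorem \ref{nmts} and Lemma \ref{yes}, it remains to show that if $h$ is the $h$-vector of a homology ball, then the instance is solvable.

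Let $A$, $\omega$ and $\ell$ be given by Lemma \ref{algebra}. Its conclusions hold in all degrees up to $D$. As $h_1=n+3$, we can write $A=S/\fa$. Let $I^\circ\subset S$ be the preimage of $\omega$. For $i\le N^5$ we have
$$\dim(S/I^\circ)_i=h_i-h_{d-i}=(H_e)_i.$$
By Lemma \ref{rigid} with $j=N^5-1$, there is a critical ideal $I$ of type $e$ with $\Hilb(S/I)=H_e$ which contains $I^\circ$ in all degrees up to $N^5$. By comparing dimensions, $I$ and $I^\circ$ agree in these degrees.

For $i=D-1$ and $i=D$ we have $\dim(S/\fa)_i=h_i=(H_{e'})_i$. So Lemma \ref{rigid} also gives a critical ideal $J$ of type $e'$ with $\Hilb(S/J)=H_{e'}$ and $\fa_i\subset J_i$ for $i\le D$. In particular $J_D=\fa_D$.

Let $i\le N^5$. Clearly $\fa_i\subset(I\cap J)_i$. Conversely, the image in $A$ of an element of $(I\cap J)_i$ lies in $\omega_i$. It is annihilated by $\ell^{D-i}$, because $J_D=\fa_D$, and therefore it is zero. Thus $\fa_i=(I\cap J)_i$, and
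$$\dim(S/(I+J))_i=(H_e)_i+(H_{e'})_i-h_i=q_i.$$
By Lemma \ref{no} the instance is solvable.
\end{proof}

Theorem \ref{main} is stable under a strong restriction on the number of vertices. Our balls have $d+n+3$ vertices, and $d$ may be increased freely. So for every fixed $\varepsilon>0$ the problem remains NP-hard for balls with at most $d+d^{\varepsilon}$ vertices. The theorem also shows that, unless $\mathrm{NP}=\mathrm{coNP}$, there is no complete system of necessary conditions whose failure always has a short, efficiently checkable witness.

On the other hand, the dimension grows in our reduction. The theorem excludes an efficiently checkable description uniform in the dimension, such as Theorem \ref{gthm} or the one conjectured in \cite{bl2}. It does not exclude a separate description in each fixed dimension. We also do not know whether it holds for shellable or vertex decomposable balls.

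The reduction gives explicit gaps in the set of $h$-vectors of balls, even when the $h$-vector of the boundary is fixed.

\begin{example}
Let $m=2$, $M=6$ and $(a_1,a_2)=(b_1,b_2)=(1,3)$. Let $h$, $h'$ and $h''$ be the vectors obtained from the targets $(2,6)$, $(3,5)$ and $(4,4)$, with the same $d$. The types $e$ and $e'$ do not depend on the targets, so the three vectors have the same differences $h_i-h_{d-i}$. The polynomials $\tau-\tau'$ and $\tau'-\tau''$ are monomial multiples of $[L][3L]$ and $[L]^2$, so $h\le h'\le h''$ coordinatewise. The first and the third instance are solvable, and the second is not. Hence $h$ and $h''$ are $h$-vectors of PL balls, while $h'$ is not the $h$-vector of any homology ball.
\end{example}

\end{document}
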